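\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\Re}{\operatorname{Re}}

\title{Central limit theorem for waves in a random medium:\\
the Gaussian conjecture for the It\^o--Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the It\^o--Schr\"odinger equation, the standard model for a wave beam in a random medium. For a fixed medium of any strength, in any dimension, we prove that the wave becomes a circular complex Gaussian field as the distance of propagation tends to infinity. All moments converge, so the intensity is asymptotically exponential and the scintillation index tends to one. Plane waves, point sources and beams are covered. The proof writes the wave as a weighted Fourier transform of a regular stationary process. It combines the frequency averaging idea of Peligrad and Wu with a self-averaging estimate valid at all scales.
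\end{abstract}

\section{Introduction}

Laser light that has crossed a long stretch of turbulent air forms a granular pattern called speckle. The usual model for this phenomenon is the It\^o--Schr\"odinger equation
\begin{equation}\label{IS}
du=\frac i2\Delta u\,dt-\frac\sigma2u\,dt+iu\,B(dt,x),\qquad u(0,\cdot)=u_0 .
\end{equation}
Here $t\ge0$ is the distance along the axis of propagation and $x\in\R^d$ is the transverse position. The medium $B$ is a real centered Gaussian field with $EB(t,x)B(t',x')=\min(t,t')R(x-x')$, and $\sigma=R(0)$. The equation was studied by Dawson and Papanicolaou (1984); see Garnier and S\o lna (2009) for its derivation from the wave equation.

The mean and covariance of $u$ are explicit, but its law is not. The \emph{Gaussian conjecture} asserts that $u(t,\cdot)$ becomes a centered circular complex Gaussian field as $t\to\infty$. In particular, the intensity $I=|u(t,x)|^2$ should become exponentially distributed, and the scintillation index $\operatorname{Var}(I)/(EI)^2$ should tend to $1$. Our problem is to prove this.

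Formal derivations were given by Zavorotnyi, Klyatskin and Tatarskii (1977) and Dashen (1979); see also Fouque, Papanicolaou and Samuelides (1998). Among rigorous results, Garnier and S\o lna (2016) computed fourth moments. Bal, Komorowski and Ryzhik (2011), for a related model, and Gu and Komorowski (2021) obtained Gaussian limits for the phase-compensated Fourier transform of the wave. The closest work is Bal and Nair (2025), where the Gaussian limit of the field itself is proved by computing all moments. These theorems concern weak coupling limits: the strength of the medium tends to zero, while the mean number of scatterings $\sigma t$ stays bounded or diverges very slowly. To our knowledge the conjecture has not been proved for any fixed medium. We prove it for every fixed medium with a continuous power spectrum that decays fast enough.

The starting point is an idea of Peligrad and Wu (2010). They showed that the Fourier transform of a regular stationary ergodic sequence is asymptotically circular Gaussian at almost every frequency, with no rate of mixing. Regularity lets one approximate the sequence by a simpler one. After integration over the frequency, the error in the transform is controlled by the $L^2$ error of a single term, whatever the length of the sum (see the proof of their Lemma~4.3).

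The same structure is present in \eqref{IS}. The response of the last slab of the medium to a plane wave of wave number $k$ is a regular stationary process in $k$. The observed field is an integral of this process against random weights, and the earlier part of the medium supplies the average over frequencies. This gives a conditional central limit theorem (Lemma~\ref{clt}). The main additional work is to show that the conditional variance is almost deterministic (Lemmas~\ref{disp} and~\ref{self}). For self-averaging in other scaling limits, see Bal (2004) and Papanicolaou, Ryzhik and S\o lna (2007).

We now fix the framework. Write $R(x)=\int e^{iq\cdot x}\rho(q)\,dq$, where $\rho\ge0$ is even. For a given $t$, place the observation plane at $s=0$ and the source at $s=-t$. Throughout, $r=|s|$ is the distance that remains to be traveled. In these coordinates $B(ds,x)=\int e^{iq\cdot x}\beta(ds,dq)$, where $\beta$ is a Gaussian orthogonal random measure with intensity $\rho(q)\,dq\,ds$ and $\overline{\beta(ds,dq)}=\beta(ds,-dq)$. Let $(\F_s)$ be its filtration. For $\zeta=(\eta,\xi)\in\R^{2d}$ put
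\[
W_\zeta f(y)=e^{i\xi\cdot(y-\eta/2)}f(y-\eta).
\]
Then
\begin{equation}\label{weyl}
W_\zeta W_{\zeta'}=e^{i(\xi\cdot\eta'-\eta\cdot\xi')/2}W_{\zeta+\zeta'},\qquad
e^{ir\Delta/2}e^{iq\cdot x}e^{-ir\Delta/2}=W_{(rq,q)} .
\end{equation}
For $v_s=e^{ir\Delta/2}u(t+s)$, equation \eqref{IS} becomes
\begin{equation}\label{v}
dv_s=-\frac\sigma2v_s\,ds+i\int W_{(rq,q)}v_s\,\beta(ds,dq).
\end{equation}
We have $v_0=u(t,\cdot)$ and $v_{-t}=f_t$, where $f_t=e^{it\Delta/2}u_0$ is the wave that would be observed in the absence of the medium.

We write $\|\cdot\|_p$ for the norm of $L^p(\Omega)$, and $\tn{F}_p=\sup_y\|F(y)\|_p$. A \emph{datum} at $s_0$ is a jointly measurable, $\F_{s_0}$-measurable field $f$ with $\tn f_p<\infty$ for all $p$. Each $W_\zeta$ preserves these norms, so Picard iteration solves \eqref{v} uniquely from any datum. This is the usual mild solution, and it defines $u(t,x)$ whenever $f_t$ is bounded and continuous. Picard iteration also solves \eqref{v} in $L^2(\R^d)$, and there It\^o's formula shows that $\|v_s\|_{L^2}$ is almost surely constant.

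Section~\ref{main} states the theorems and Section~\ref{ex} applies them to the standard sources. All proofs are in Section~\ref{proofs}.

\section{Main results}\label{main}

Our assumption on the medium is that, for some $\alpha>0$,
\begin{equation}\label{medium}
\rho\text{ is continuous},\qquad\rho\not\equiv0,\qquad\rho(q)\le C(1+|q|)^{-d-2-\alpha}.
\end{equation}
The incident wave may depend on $t$. We assume that $f_t\not\equiv0$ is bounded and continuous, and that
\begin{equation}\label{source}
\log\frac{\sup|f_t|^2}{\Lambda_t}=o(t),\qquad\text{where }
\Lambda_t=\sup_x\,t^{-3d/2}\int_{|y-x|\le t^{3/2}}|f_t(y)|^2\,dy .
\end{equation}
Let $\Sigma=\int qq^{\mathsf T}\rho(q)\,dq$, let $\Phi$ be the centered Gaussian density with covariance $\Sigma/3$, and put
\[
\Phi_h(y)=\Phi(y)\exp\Bigl(\frac{3i}2\,h\cdot y-\frac18\,h\cdot\Sigma h\Bigr).
\]
We observe the wave near arbitrary points $x_t\in\R^d$, on the scale $t^{-1/2}$ of a speckle grain:
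\[
U_t(h)=\Lambda_t^{-1/2}u(t,x_t+h/\sqrt t),\qquad h\in\R^d .
\]

\begin{theorem}\label{T1}
Assume \eqref{medium} and \eqref{source}. For fixed $h,h'$, as $t\to\infty$, we have $E\overline{U_t(h)}U_t(h')=K_t(h,h')+o(1)$, where
\begin{equation}\label{K}
K_t(h,h')=\frac1{\Lambda_t}\int\Phi_{h'-h}(y)\,
\overline{f_t\Bigl(x_t+\frac h{\sqrt t}-t^{3/2}y\Bigr)}\,
f_t\Bigl(x_t+\frac{h'}{\sqrt t}-t^{3/2}y\Bigr)\,dy
\end{equation}
is bounded in $t$. Let $h_1,\dots,h_n\in\R^d$, and let $t\to\infty$ along any sequence on which $K_t(h_j,h_l)\to K_{jl}$ for all $j,l$. Then
\[
(U_t(h_1),\dots,U_t(h_n))\Rightarrow(N_1,\dots,N_n),
\]
a centered complex Gaussian vector with $E\overline{N_j}N_l=K_{jl}$ and $EN_jN_l=0$.
\end{theorem}

By \eqref{K}, the largest mean intensity in the observation plane is of order $\Lambda_t$. The next theorem gives the convergence of moments, which is the form in which the conjecture is often stated.

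\begin{theorem}\label{T2}
Assume \eqref{medium} and \eqref{source}. For every $p\ge1$,
\begin{equation}\label{mom}
\limsup_{t\to\infty}\,\sup_x\,\Lambda_t^{-p}E|u(t,x)|^{2p}<\infty .
\end{equation}
Hence all mixed moments converge in Theorem~\ref{T1}. If $I_t=|u(t,x_t)|^2$ satisfies $\liminf EI_t/\Lambda_t>0$, then $I_t/EI_t$ converges in law to the exponential distribution with mean $1$, and
\[
EI_t^n/(EI_t)^n\to n!,\qquad n\ge1 .
\]
In particular, the scintillation index tends to $1$.
\end{theorem}

\begin{remark}[The incident wave]
Since $Eu(t,\cdot)=e^{-\sigma t/2}f_t$, an exponentially sharp focus in the observation plane can leave a deterministic component in the field. Condition \eqref{source} rules this out. It imposes no other restriction on the shape of the source.
\end{remark}

\begin{remark}[The medium]
No smallness is assumed. Condition \eqref{medium} holds for a Gaussian covariance and for the von K\'arm\'an spectrum with a Gaussian inner scale cutoff. It excludes the pure Kolmogorov power law, for which $\Sigma$ is infinite. Our constants depend on $\rho$, so the weak coupling theorems quoted above are not special cases of ours.
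\end{remark}

\section{Examples}\label{ex}

In each example the limit is a centered circular Gaussian field indexed by $h$. Finite-dimensional laws and all moments converge, and the scintillation index tends to $1$. We write $\delta=h'-h$.

\begin{example}[Plane wave]
If $u_0=1$, then $f_t=1$. The field $u(t,h/\sqrt t)$ converges, with limiting covariance
\[
\int\Phi_\delta(y)\,dy=\exp(-\delta\cdot\Sigma\delta/2).
\]
In particular, $u(t,x)$ converges in law to a standard complex Gaussian variable for every $x$.
\end{example}

\begin{example}[Point source]
If $u_0$ is the unit mass at the origin, then $f_t(y)=(2\pi it)^{-d/2}e^{i|y|^2/2t}$. The field $(2\pi t)^{d/2}u(t,h/\sqrt t)$ converges, with limiting covariance
\[
\int\Phi_\delta(y)e^{-i\delta\cdot y}\,dy=\exp(-\delta\cdot\Sigma\delta/6).
\]
\end{example}

\begin{example}[Beams]
Let $0\ne u_0\in L^1\cap L^2$. By the Fresnel formula, $\sup|f_t|^2\le Ct^{-d}$, and the measures $t^d|f_t(ty)|^2dy$ are tight, with mass $\|u_0\|_{L^2}^2$. So $\Lambda_t\sim\|u_0\|_{L^2}^2t^{-3d/2}$ and \eqref{source} holds. Also
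\[
\|f_t(\cdot+\delta/\sqrt t)-f_t\|_{L^2}=\|u_0(\cdot+\delta/\sqrt t)-u_0\|_{L^2}\to0 .
\]
Therefore, for every $y_0$, the field $t^{3d/4}u(t,t^{3/2}y_0+h/\sqrt t)$ converges, with limiting covariance $\|u_0\|_{L^2}^2\Phi_\delta(y_0)$.
\end{example}

\section{Proofs}\label{proofs}

We begin with notation and five lemmas. Positive constants $C,c$ may depend on $d$ and $\rho$, and on the parameters $p$ and $A$ where these occur. For $p\ge2$ and adapted $F$, scalar or Hilbert space valued, Burkholder's and Minkowski's inequalities give
\begin{equation}\label{BDG}
\Bigl\|\iint F\,d\beta\Bigr\|_p^2\le C\int\Bigl\|\int|F|^2\rho\,dq\Bigr\|_{p/2}ds\le C\iint\|F\|_p^2\,\rho\,dq\,ds .
\end{equation}

Let $\tau_hf=f(\cdot+h)$. For a solution $v$ of \eqref{v}, set
\[
H^h_s=\overline{v_s}\,\tau_hv_s,\qquad G^h_{s,q}=\overline{v_s}\,W_{(rq,q)}\tau_hv_s .
\]
Since $\tau_hW_{(rq,q)}=e^{iq\cdot h}W_{(rq,q)}\tau_h$, It\^o's formula gives
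\begin{equation}\label{H}
dH^h_s=\int\bigl(e^{iq\cdot h}\tau_{-rq}H^h_s-H^h_s\bigr)\rho(q)\,dq\,ds
+i\int\bigl(e^{iq\cdot h}G^h_{s,q}-\tau_{rq}G^h_{s,q}\bigr)\beta(ds,dq).
\end{equation}
Let $(r_j,q_j)$ be a Poisson process on $(0,\infty)\times\R^d$ with intensity $dr\,\rho(q)\,dq$. For a bounded set $I$, put
\[
\xi_I=\sum_{r_j\in I}q_j,\qquad\eta_I=\sum_{r_j\in I}r_jq_j,\qquad
\pi^h_I(dy)=E(e^{ih\cdot\xi_I};\,\eta_I\in dy).
\]
By \eqref{H},
\begin{equation}\label{mean}
E(H^h_{-\ell}\mid\F_{-r})=\pi^h_{[\ell,r]}*H^h_{-r},\qquad0\le\ell\le r .
\end{equation}

These kernels have width $r^{3/2}$. Accordingly, for $r\ge1$ define
\[
[a]_{r,n}=\max_{|\gamma|\le n}r^{3|\gamma|/2}\|\partial^\gamma a\|_{L^1},\qquad
w_r(y)=2^{-d}r^{-3d/2}\exp\Bigl(-r^{-3/2}\sum_j|y_j|\Bigr).
\]
Every $a\in W^{2d,1}$ satisfies $a=w_r*\prod_j(1-r^3\partial_j^2)a$. Hence
\begin{equation}\label{conv}
\tn{a*F}_p\le2^d[a]_{r,2d}\,\tn{w_r*F}_p .
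\end{equation}
Mollifying $w_r$ on the scale $r^{3/2}$ and multiplying by a constant gives a function $\tilde w_r\ge w_r$ with $[\tilde w_r]_{r,2d+1}\le C$.

\begin{lemma}\label{kernel}
Let $r\ge1$ and $|h|\le Ar^{-1/2}$.
\begin{enumerate}
\item[(i)] If $0\le\ell\le r/2$, then $\pi^h_{[\ell,r]}=\pi'+\pi''$, with $[\pi']_{r,2d+1}\le C$ and $\|\pi''\|_{TV}\le Ce^{-cr}$.
\item[(ii)] If $1\le\ell\le r$, then $[a*\pi^h_{[\ell,r]}]_{r,2d+1}\le C[a]_{\ell,2d+1}$.
\item[(iii)] If $\ell$ and $h_0$ are fixed and $h=h_0/\sqrt r$, then $r^{3d/2}\pi'(r^{3/2}\,\cdot)\to\Phi_{h_0}$ in $W^{2d,1}$ as $r\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\rho_0\le\rho$ which is the square of a nonzero real $C_c^\infty$ function. Split the Poisson process into independent parts corresponding to $\rho_0$ and $\rho-\rho_0$. Cut $[r/2,r]$ into $2d+2$ equal intervals $J$. Let $\Omega_J$ be the event that the first part has at least $cr$ points in $J$, where $c$ is so small that $P(\Omega_J^c)\le Ce^{-cr}$. Let $\pi'_J(dy)=E(e^{ih\cdot\xi_J};\,\Omega_J,\ \eta_J\in dy)$. This measure is absolutely continuous, with total variation at most $1$.

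Condition on the times $r_1,\dots,r_n$ of these points and on all other points. For a test function $F$,
\[
(\nabla F)(\eta_J)=\frac1n\sum_{j=1}^nr_j^{-1}\nabla_{q_j}[F(\eta_J)].
\]
Integrate by parts in each $q_j$. The scores $\nabla\log\rho_0(q_j)$ are independent, centered and square integrable. So, for $n\ge cr$, the conditional expectation of $e^{ih\cdot\xi_J}\nabla F(\eta_J)$ is bounded by
\[
Cr^{-1}(n^{-1/2}+|h|)\sup|F|\le Cr^{-3/2}\sup|F| .
\]
Thus $\|\nabla\pi_J'\|_{TV}\le Cr^{-3/2}$. Let $\pi'$ be the convolution of $\pi^h_{[\ell,r/2]}$ with all the $\pi_J'$. Placing each derivative on a different factor proves (i).

Part (ii) is immediate if $r\le2\ell$. Otherwise use (i), placing the derivatives on $\pi'$ in $a*\pi'$ and on $a$ in $a*\pi''$.

The vector $(r^{-3/2}\eta_{[\ell,r]},r^{-1/2}\xi_{[\ell,r]})$ converges in law to a centered Gaussian vector $(\eta,\xi)$, with covariances $\Sigma/3$ and $\Sigma$ and cross-covariance $\Sigma/2$. For this vector, $E(e^{ih_0\cdot\xi};\eta\in dy)=\Phi_{h_0}(y)\,dy$. The functions in (iii) are bounded in $W^{2d+1,1}$, and they are tight because $|\pi'|\le\pi^0_{[\ell,r]}$. So they converge to $\Phi_{h_0}$ in $L^1$ and, by interpolation, in $W^{2d,1}$.
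\end{proof}

The next lemma says that the intensity of any wave loses its structure on the scale of the medium, at a rate independent of the wave. Equation \eqref{kin} below is the transport form of the classical fourth moment equation; see Tatarskii (1971). We estimate it by the method of Nash (1958), after comparing the damped and undamped flows as in Haraux (1989).

\begin{lemma}\label{disp}
Let $\phi,\psi$ solve \eqref{v} in $L^2(\R^d)$ on $[s-T,s]$, starting from deterministic unit vectors, with $T\ge1$. If $|q|\ge T^{-1/25}$, then
\[
E|\langle\phi_s,W_{(rq,q)}\psi_s\rangle|^2\le CT^{-1/25}.
\]
\end{lemma}

\begin{proof}
Put $\gamma_s(\zeta)=\langle\phi_s,W_\zeta\psi_s\rangle$, the inner product being linear in its second entry. For $\zeta=(\eta,\xi)$ and $x=\eta-r\xi$, It\^o's formula and \eqref{weyl} give
\[
d\gamma_s(\zeta)=-(\sigma-R(x))\gamma_s(\zeta)\,ds+2\int\sin(q\cdot x/2)\,\gamma_s(\zeta+(rq,q))\,\beta(ds,dq).
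\]
Hence $S_s(x,\xi)=E|\gamma_s(x+r\xi,\xi)|^2$ satisfies, along characteristics,
\begin{equation}\label{kin}
\begin{gathered}
\partial_sS+\xi\cdot\nabla_xS=LS,\\
LF(x,\xi)=2\int(1-\cos q\cdot x)\,[F(x,\xi+q)-F(x,\xi)]\,\rho(q)\,dq .
\end{gathered}
\end{equation}
We have $0\le S_s\le1$, and $\iint S_s=(2\pi)^d$ by Plancherel's theorem. We must bound $S_s(0,q)$.

We first show that
\begin{equation}\label{nash}
\|S_{s-T+n}\|_{L^2}^2\le Cn^{-d/2},\qquad1\le n\le T .
\end{equation}
Under the Fourier transform in $\xi$, with dual variable $z$, the operator $-L$ becomes multiplication by
\begin{equation}\label{D}
D(x,z)=2\int(1-\cos q\cdot x)(1-\cos q\cdot z)\rho(q)\,dq\ge c\min(1,|x|^2)\min(1,|z|^2).
\end{equation}
To see the inequality, take a ball on which $\rho\ge c$. For $x\ne0$, the part of the ball where $1-\cos q\cdot x\le\varepsilon\min(1,|x|^2)$ is a union of slabs of total volume at most $C\sqrt\varepsilon$. The same holds for $z$, and we take $\varepsilon$ small.

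Let $\mathcal E(F)=-\langle F,LF\rangle$. Fix a unit interval $[s',s'+1]\subset[s-T,s]$, and put
\[
F=S_{s'},\qquad F_\lambda(x,\xi)=F(x-\lambda\xi,\xi),\qquad
J=\|S_{s'}\|_{L^2}^2-\|S_{s'+1}\|_{L^2}^2 .
\]
Then $J=2\int_0^1\mathcal E(S_{s'+\lambda})\,d\lambda$. Since $-L$ is bounded and nonnegative, $\|LS\|_{L^2}^2\le C\mathcal E(S)$. Duhamel's formula therefore gives $\|S_{s'+\lambda}-F_\lambda\|_{L^2}^2\le CJ$ for $0\le\lambda\le1$. Consequently $\int_0^1\mathcal E(F_\lambda)\,d\lambda\le CJ$.

Let $\widehat F(k,z)$ be the unitary Fourier transform in both variables. For $0<\delta\le1$, \eqref{D} gives
\[
\|F\|_{L^2}^2\le\iint_{|x+\lambda\xi|\le\delta}|F|^2+\iint_{|z-\lambda k|\le\delta}|\widehat F|^2+C\delta^{-4}\mathcal E(F_\lambda).
\]
Average over $\lambda\in[0,1]$. If $|\xi|\ge8\delta$, the condition $|x+\lambda\xi|\le\delta$ holds on a set of $\lambda$ of measure at most $1/4$. If $|\xi|<8\delta$, it forces $|x|\le9\delta$. Since $F$ is bounded, the first term averages to at most $\frac14\|F\|_{L^2}^2+C\delta^{2d}$. So does the second, since $\widehat F$ is bounded. Thus
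\[
\|F\|_{L^2}^2\le C\delta^{2d}+C\delta^{-4}J .
\]
Taking $\delta^{2d}$ to be a small multiple of $\|F\|_{L^2}^2$ yields $J\ge c(\|F\|_{L^2}^2)^{1+2/d}$. Iteration proves \eqref{nash}.

We now pass to a pointwise bound. Let $X_\lambda=(x,\xi)$ be the Markov process started at $(0,q)$ that moves by $\dot x=-\xi$ and jumps from $\xi$ to $\xi+q'$ at rate $2(1-\cos q'\cdot x)\rho(q')\,dq'$. By \eqref{kin}, $S_{s-\lambda}(X_\lambda)$, $0\le\lambda\le T$, is a bounded martingale. The total jump rate lies between $c\min(1,|x|^2)$ and $4\sigma$. Given that a jump occurs, its size has density at most $C(1+|q'|^2)\rho(q')\le C$.

Put $\delta=T^{-1/25}$. We may assume that $T$ is large. A path of constant speed at least $\delta$ spends time at most $2/\delta$ in $\{|x|\le1\}$. So it survives for time $\delta^{-2}$ without jumping with probability at most $C\delta$. The speed after the first jump is below $\delta$ with probability at most $C\delta^d$. Hence, outside an event of probability $C\delta$, the first two waiting times satisfy $t_1\le\delta^{-2}$ and $\delta\le t_2\le\delta^{-2}$.

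The waiting times and the two jumps $q_1,q_2$ have joint density at most $16\rho(q_1)\rho(q_2)$. Just after the second jump the process is at
\[
(-t_1q-t_2(q+q_1),\ q+q_1+q_2).
\]
As a function of $(q_1,q_2)$, this point has Jacobian $t_2^d$ in absolute value. Optional stopping, the Cauchy--Schwarz inequality in $(q_1,q_2)$ and \eqref{nash} now give
\[
S_s(0,q)\le C\delta+C\delta^{-4}\delta^{-d/2}\|\rho\|_{L^2}^2\,T^{-d/4}\le C\delta .
\]
The last step uses $5+d/2\le25d/4$.
\end{proof}

\begin{lemma}\label{self}
Let $v$ solve \eqref{v} on $[-t,0]$ from any datum. Let $p\ge2$ and $m=\tn{w_t*|v_{-t}|^2}_p$. For $1\le\ell\le t$,
\begin{equation}\label{A1}
\tn{w_\ell*|v_{-\ell}|^2}_p\le Cm,
\end{equation}
where $C$ depends only on $d,\rho,p$. If $|h|\le At^{-1/2}$ and $a\in W^{2d+1,1}$, then
\begin{equation}\label{A2}
\tn{a*(H^h_{-\ell}-E(H^h_{-\ell}\mid\F_{-t}))}_p\le C\ell^{-c}[a]_{\ell,2d+1}\,m .
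\end{equation}
\end{lemma}

\begin{proof}
Let $M(r)=\sup_{r\le r'\le t}\tn{w_{r'}*|v_{-r'}|^2}_p$, which is finite. We claim that, for $1\le r\le t$ and $s=-r$,
\begin{equation}\label{claim}
\tn{w_r*G^h_{s,q}}_p\le C\varepsilon(r,q)M(r),
\end{equation}
where
\[
\varepsilon(r,q)=r^{-1/(100p)}+\min(1,|q|r^{-1/2})+\mathbf 1\{|q|<r^{-1/100}\}+\mathbf 1\{r+r^{1/4}>t\}.
\]
By Cauchy--Schwarz the left side of \eqref{claim} is at most $M(r)$. So we may assume that both indicators vanish.

Put $T=r^{1/4}$, fix $y_0$, and let $\chi=w_r(y_0-\cdot)^{1/2}$. Then
\begin{equation}\label{chi}
|\chi(y)-\chi(y')|\le C\min(1,r^{-3/2}|y-y'|)\,(\chi(y)+\chi(y')).
\end{equation}
For $s'=-r'\in[s-T,s]$, the $L^2$-valued process $\chi\tau_hv_{s'}$ satisfies \eqref{v} with the additional term $i\int e_{s',q}\,\beta(ds',dq)$, where
\[
e_{s',q}=(e^{iq\cdot h}\chi-\tau_{-r'q}\chi)\,W_{(r'q,q)}\tau_hv_{s'} .
\]
Here $r\le r'\le2r$, so $w_r\le Cw_{r'}$. By \eqref{chi}, the norm of $e_{s',q}$ in $L^{2p}(\Omega;L^2)$ is at most $C|q|r^{-1/2}M(r)^{1/2}$.

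On an interval of length at most $1$, compare $\chi\tau_hv$ with the solution of \eqref{v} that has the same initial value. By \eqref{BDG} and Gronwall's lemma, they differ by at most $Cr^{-1/2}M(r)^{1/2}$ in that norm. The evolution preserves $L^2$ norms, so the errors from successive intervals add. Let $\psi$ be the solution started from $\chi\tau_hv_{s-T}$ at $s-T$. We obtain
\[
\bigl\|\,\|\chi\tau_hv_s-\psi_s\|_{L^2}\bigr\|_{2p}\le Cr^{-1/4}M(r)^{1/2}.
\]
The same bound holds for $\chi v_s-\phi_s$, where $\phi$ is started from $\chi v_{s-T}$. Using \eqref{chi} once more to commute $\chi$ with $W_{(rq,q)}$, we get
\[
\bigl\|(w_r*G^h_{s,q})(y_0)-\langle\phi_s,W_{(rq,q)}\psi_s\rangle\bigr\|_p\le C\bigl(r^{-1/4}+\min(1,|q|r^{-1/2})\bigr)M(r).
\]
The inner product is bounded by $V=\|\phi_{s-T}\|_{L^2}\|\psi_{s-T}\|_{L^2}$, and $\|V\|_p\le CM(r)$. By Lemma~\ref{disp}, its $p$th absolute moment given $\F_{s-T}$ is at most $CT^{-1/25}V^p$. This proves \eqref{claim}.

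Let $a_r=a*\pi^h_{[\ell,r]}$ and $b_{r,q}=e^{iq\cdot h}a_r-\tau_{rq}a_r$. By \eqref{H}, \eqref{mean} and the stochastic Fubini theorem,
\[
a*\bigl(H^h_{-\ell}-E(H^h_{-\ell}\mid\F_{-t})\bigr)=i\int_{-t}^{-\ell}\!\!\int b_{r,q}*G^h_{s,q}\;\beta(ds,dq).
\]
Lemma~\ref{kernel}(ii) gives $[b_{r,q}]_{r,2d}\le C|q|r^{-1/2}[a]_{\ell,2d+1}$. By \eqref{BDG}, \eqref{conv} and \eqref{claim}, the square of the left side of \eqref{A2} is at most
\begin{equation}\label{qv}
C[a]_{\ell,2d+1}^2\int_\ell^t\kappa(r)M(r)^2\,dr,\qquad
\kappa(r)=\frac1r\int|q|^2\varepsilon(r,q)^2\rho(q)\,dq .
\end{equation}
Since $\rho$ has a finite moment of order greater than $2$, we have $\int_\ell^t\kappa(r)\,dr\le C\ell^{-c}$.

Now take $h=0$ and $a=\tilde w_\ell$. The conditional mean $a_t*|v_{-t}|^2$ has norm at most $Cm$, by \eqref{conv} and Lemma~\ref{kernel}(ii). Therefore
\[
M(\ell)^2\le Cm^2+C\int_\ell^t\kappa(r)M(r)^2\,dr,\qquad1\le\ell\le t .
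\]
Gronwall's lemma gives \eqref{A1}. Substituting this bound in \eqref{qv} gives \eqref{A2}.
\end{proof}

We turn to the last slab $[-\ell,0]$, with $\ell$ fixed. If $v$ is started at $-\ell$ from a bounded deterministic $f$, put
\[
Z(f)=v_0(0)-Ev_0(0)=v_0(0)-e^{-\sigma\ell/2}f(0).
\]
The measure $\pi^0_{[0,\ell]}$ is symmetric and has the form $e^{-\sigma\ell}\delta_0+g_\ell(y)\,dy$. By \eqref{mean},
\begin{equation}\label{iso}
E|Z(f)|^2=\int|f|^2g_\ell .
\end{equation}
So $Z$ extends to a linear isometry on $L^2(g_\ell\,dy)$. A random datum at $-\ell$ is independent of the slab, and by the Picard series it may be substituted for $f$. For deterministic $f$, let $Q(f)=E(\Re Z(f))^2$.

The next lemma is where the idea of Peligrad and Wu (2010) enters. The shear invariance used in its proof is familiar from the stochastic heat equation; see Amir, Corwin and Quastel (2011).

\begin{lemma}\label{clt}
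Let $F_n$ be data at $-\ell$ with $\sup_n\tn{F_n}_2<\infty$. Suppose that for every $\chi\in C_c^\infty$,
\begin{equation}\label{spread}
\sup_k\Bigl|\int\chi(y)F_n(y)e^{-ik\cdot y}\,dy\Bigr|\to0\qquad\text{in probability}.
\end{equation}
Then $Ee^{i\Re Z(F_n)}-Ee^{-Q(F_n)/2}\to0$.
\end{lemma}

\begin{proof}
Let $e_k(y)=e^{ik\cdot y}$ and $\Gamma(k)=Z(e_k)$. Write a Schwartz function as $f=\int\hat f(k)e_k\,dk$. By \eqref{iso},
\[
Z(f)=\int\hat f(k)\Gamma(k)\,dk .
\]
We have $W_{(rq,q)}(e_kf)=e^{-irq\cdot k}e_kW_{(rq,q)}f$. So $\Gamma(k)$ is obtained from $\Gamma(0)$ by replacing $\beta(ds,dq)$ with $e^{-irq\cdot k}\beta(ds,dq)$.

Realize $\beta$ as $\sqrt\rho$ times the unitary spatial Fourier transform of a real white noise on $[-\ell,0]\times\R^d$. The replacement is then the shear $(s,x)\mapsto(s,x+rk)$ of this noise, which preserves its law. Thus $\Gamma$ is a stationary field. By \eqref{iso} its spectral density is $g_\ell$, so the position $y$ plays the role of the frequency.

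Given $\varepsilon>0$, choose a bounded centered variable $\Gamma'(0)$ with $\|\Gamma(0)-\Gamma'(0)\|_2\le\varepsilon$ that depends only on the noise in a cone $\{|x|\le Nr\}$. This is possible by martingale convergence and truncation. Define $\Gamma'(k)$ by shearing. It depends only on the noise in $\{|x+rk|\le Nr\}$, so $\Gamma'$ is stationary with a finite range of dependence. Hence $Z'(f)=\int\hat f(k)\Gamma'(k)\,dk$ extends continuously to $f\in L^2(dy)$.

The stationary field $\Gamma-\Gamma'$ is mean square continuous, and its spectral measure $\nu$ has mass at most $\varepsilon^2$. For Schwartz $f$,
\[
E|Z(f)-Z'(f)|^2=\int|f|^2\,d\nu .
\]
It follows that $\nu$ is bounded by a multiple of $(1+g_\ell)\,dy$, and the identity extends to $L^2((1+g_\ell)\,dy)$. Choose $\chi\in C_c^\infty$ with $0\le\chi\le1$ and $\int(1-\chi)^2g_\ell\le\varepsilon^2$. Averaging over $F_n$ inside the integrals over the frequency, we get
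\begin{equation}\label{approx}
\|Z(F_n)-Z'(\chi F_n)\|_2\le2\varepsilon\tn{F_n}_2\qquad\text{for all }n .
\end{equation}

For deterministic $f\in L^2$ with compact support, write $X=\Re Z'(f)=\sum_jX_j$, where $X_j$ is the contribution of the cube $j+[0,1)^d$, $j\in\mathbb Z^d$. The $X_j$ are centered and have a finite range of dependence. We use the standard estimate for such sums (Barbour, Karo\'nski and Ruci\'nski, 1989). In $EX_je^{i\theta X}$, remove from $X$ the neighbors of $j$, then their neighbors, and apply Taylor's formula. For $|\theta|\le1$ this gives
\[
|EXe^{i\theta X}-i\theta\,EX^2\,Ee^{i\theta X}|\le C_\varepsilon\sum_jE|X_j|^3\le C_\varepsilon\|\hat f\|_{L^\infty}\|\hat f\|_{L^2}^2 .
\]
Integrating this differential inequality shows that $|Ee^{iX}-e^{-EX^2/2}|$ obeys the same bound. For $f=\chi F_n$ the bound tends to zero in probability, by \eqref{spread}.

Both $Ee^{iX}$ and $e^{-EX^2/2}$ are bounded Lipschitz functions of the real variable $X\in L^2(\Omega)$. We apply this conditionally on $F_n$, use \eqref{approx}, and let $\varepsilon\to0$.
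\end{proof}

\begin{lemma}\label{circ}
There is a function $\tilde g_\ell$ with $|\tilde g_\ell|\le g_\ell$ such that
\[
EZ(f)^2=\int f(y)f(-y)\tilde g_\ell(y)\,dy,
\]
and $\|\tilde g_\ell\|_{L^1}\to0$ as $\ell\to\infty$.
\end{lemma}

\begin{proof}
By It\^o's formula, $\Pi_s(y)=Ev_s(y)v_s(-y)$ satisfies
\[
\partial_s\Pi_s=-\sigma\Pi_s-\int W_{(rq,2q)}\Pi_s\,\rho(q)\,dq .
\]
So $\Pi_0(0)=\int\Pi_{-\ell}\,d\mu_\ell$, where $\mu$ solves the transposed equation
\begin{equation}\label{mu}
\partial_r\mu_r=-\sigma\mu_r-\int W_{(-rq,2q)}\mu_r\,\rho(q)\,dq,\qquad\mu_0=\delta_0 .
\end{equation}
By the Dyson series, the evolution \eqref{mu} from $r_1$ to $r$ is dominated by convolution with $\pi^0_{[r_1,r]}$. Also $\mu_r=e^{-\sigma r}\delta_0+\tilde g_r\,dy$, with $|\tilde g_r|\le g_r$. This gives the formula.

By \eqref{weyl}, the generator in \eqref{mu} is unitarily equivalent on $L^2$ to multiplication by $-\sigma-R(2y)$. This function is at most $-c$, since $|R(y)|<\sigma$ for $y\ne0$ and $R$ vanishes at infinity. So the evolution contracts $L^2$ norms exponentially.

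Start it at $r_1$ from a bounded function with compact support. As $r\to\infty$, the $L^1$ norm of the solution on $\{|y|\le r^2\}$ tends to zero by Cauchy--Schwarz. Its $L^1$ norm outside this ball tends to zero by domination, because $E|\eta_{[r_1,r]}|^2\le Cr^3$. By density, the solution from any $L^1$ function tends to zero in $L^1$. Hence $\limsup_r\|\mu_r\|_{TV}\le e^{-\sigma r_1}$ for every $r_1$.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}

By linearity and the translation invariance of the law of $B$, we may take $\Lambda_t=1$ and $x_t=0$. Let $v$ be the solution with $v_{-t}=f_t$. By \eqref{source} and Cauchy--Schwarz,
\begin{equation}\label{norm}
\sup_{h,y}|w_t*H^h_{-t}(y)|\le C,\qquad e^{-ct}\sup|f_t|^2\to0\quad\text{for every }c>0 .
\end{equation}

\medskip\noindent\textit{Step} 1. \textit{Second moments.}

Apply \eqref{mean}, Lemma~\ref{kernel}(i), \eqref{conv} and \eqref{norm}. For large $t$,
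\begin{equation}\label{L2}
\tn{v_{-\ell}}_2\le C,\qquad0\le\ell\le t/2 .
\end{equation}
For fixed $\ell\ge0$ and $h$, Lemma~\ref{kernel}(iii) gives in the same way, uniformly in $x$,
\begin{equation}\label{cov}
EH^{h/\sqrt t}_{-\ell}(x)=\int\Phi_h(y)H^{h/\sqrt t}_{-t}(x-t^{3/2}y)\,dy+o(1),
\end{equation}
and the integral is bounded by $C[\Phi_h]_{1,2d}$. The case $\ell=0$ is the first assertion of the theorem.

Small translations almost commute with the evolution over a fixed slab. Indeed, $\tau_hv$ solves \eqref{v} with $e^{iq\cdot h}W_{(rq,q)}$ in place of $W_{(rq,q)}$. Let $v'$ be the solution of \eqref{v} started at $-\ell$ from $\tau_hv_{-\ell}$. Then \eqref{BDG}, \eqref{L2} and Gronwall's lemma give
\begin{equation}\label{comm}
\tn{v'_s-\tau_hv_s}_2\le C(\ell)|h|,\qquad-\ell\le s\le0 .
\end{equation}

\medskip\noindent\textit{Step} 2. \textit{No wave number dominates.}

Fix $\ell\ge1$ and $\chi\in C_c^\infty$, and put $b(k)=\int\chi v_{-\ell}\,e^{-ik\cdot y}dy$. We show that $\sup_k|b(k)|\to0$ in probability as $t\to\infty$. By a change of variables and \eqref{L2},
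\begin{equation}\label{shift}
E\sup_k\Bigl|\int\chi\,(\tau_hv_{-\ell})\,e^{-ik\cdot y}dy-e^{ik\cdot h}b(k)\Bigr|\le C(\chi)|h| .
\end{equation}

Fix an integer $n\ge2$, a number $A>0$ and a depth $\ell'>\ell$. Let $h=(At^{-1/2},0,\dots,0)$, and define the filters
\[
D_l=\frac1n\sum_{j=0}^{n-1}e^{-2\pi ijl/n}\tau_{jh},\qquad0\le l<n .
\]
For each $k$ there is an $l$ with $|n^{-1}\sum_je^{ij(k\cdot h-2\pi l/n)}|\ge1/2$. Let $v^l$ be the solution started at $-\ell'$ from $D_lv_{-\ell'}$. By \eqref{shift}, \eqref{comm} and Cauchy--Schwarz,
\begin{equation}\label{max}
\sup_k|b(k)|^2\le C(\ell,\chi)\max_l\,(w_\ell*|v^l_{-\ell}|^2)(0)+o_P(1).
\end{equation}
The function $|D_lv_{-\ell'}|^2$ is a linear combination of translates of the $H^{jh}_{-\ell'}$, $|j|<n$. Apply \eqref{A1} to $v^l$, and then \eqref{A2} to $v$ with $a=\tilde w_{\ell'}$. This gives
\[
\tn{w_\ell*|v^l_{-\ell}|^2}_2\le C\tn{\tilde w_{\ell'}*|D_lv_{-\ell'}|^2}_2\le C\tn{D_lv_{-\ell'}}_2^2+C(n,A)(\ell')^{-c},
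\]
where $C$ does not depend on $n$, $A$ or $\ell'$. By \eqref{L2} and \eqref{cov},
\[
\limsup_{t\to\infty}\tn{D_lv_{-\ell'}}_2^2\le C(n^{-1}+\omega(A)),\qquad\omega(A)=\sup_{|h_0|\ge A}[\Phi_{h_0}]_{1,2d},
\]
and $\omega(A)\to0$ as $A\to\infty$. A union bound and Chebyshev's inequality in \eqref{max} now yield
\[
\limsup_{t\to\infty}P\bigl(\sup_k|b(k)|>\varepsilon\bigr)\le C(\ell,\chi)\,\varepsilon^{-4}\,n\bigl(n^{-1}+\omega(A)+C(n,A)(\ell')^{-c}\bigr)^2 .
\]
The right side tends to zero when we let $\ell'\to\infty$, then $A\to\infty$, then $n\to\infty$.

\medskip\noindent\textit{Step} 3. \textit{The central limit theorem.}

Fix $z_1,\dots,z_n\in\mathbb C$ and let $Y=\sum_jz_jU_t(h_j)$. By the Cram\'er--Wold device it suffices to prove that
\begin{equation}\label{goal}
Ee^{i\Re Y}-e^{-E|Y|^2/4}\to0 .
\end{equation}
Constants may now depend on the $z_j$ and $h_j$, but not on $\ell$. Fix $\ell\ge1$ and put $F=\sum_jz_j\tau_{h_j/\sqrt t}\,v_{-\ell}$. By \eqref{L2} and \eqref{comm}, $\tn F_2\le C$ and
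\begin{equation}\label{YZ}
\limsup_{t\to\infty}\|Y-Z(F)\|_2\le Ce^{-\sigma\ell/2}.
\end{equation}
By Step 2 and \eqref{shift}, $F$ satisfies \eqref{spread}. So Lemma~\ref{clt} gives
\[
Ee^{i\Re Z(F)}-Ee^{-Q(F)/2}\to0\qquad\text{as }t\to\infty .
\]
By \eqref{iso} and Lemma~\ref{circ},
\[
2Q(F)=\int|F|^2g_\ell+\Re\int F(y)F(-y)\tilde g_\ell(y)\,dy .
\]
The second term has $L^1(\Omega)$ norm at most $C\|\tilde g_\ell\|_{L^1}$. The first has mean $E|Z(F)|^2$. By Lemma~\ref{kernel}(i), $g_\ell$ is within $Ce^{-c\ell}$ in $L^1$ of a function $a$ with $[a]_{\ell,2d+1}\le C$. Moreover, $|F|^2$ is a linear combination of translates of the functions $H_{-\ell}^{(h_l-h_j)/\sqrt t}$. So \eqref{A2} and \eqref{L2} show that the first term is within $C\ell^{-c}$ of its mean in $L^1(\Omega)$. Together with \eqref{YZ}, this gives
\[
\limsup_{t\to\infty}\bigl|Ee^{i\Re Y}-e^{-E|Y|^2/4}\bigr|\le C\bigl(\ell^{-c}+\|\tilde g_\ell\|_{L^1}\bigr).
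\]
Letting $\ell\to\infty$ proves \eqref{goal}. \qed

\subsection{Proof of Theorem \ref{T2}}

Keep the normalization \eqref{norm}, and let $p\ge2$. By Duhamel's formula for \eqref{v} and the first inequality in \eqref{BDG},
\[
\|v_{-1}(y)\|_{2p}^2\le Ce^{-\sigma t}\sup|f_t|^2+C\int_1^te^{-\sigma r}\Bigl\|\int|v_{-r}(y-rq)|^2\rho(q)\,dq\Bigr\|_p\,dr .
\]
If $J$ is a unit cube with center $q_J$ and $r\ge1$, then
\[
\int_J|v_{-r}(y-rq)|^2\,dq\le Cr^{d/2}\,(w_r*|v_{-r}|^2)(y-rq_J).
\]
By \eqref{medium}, $\sum_J\sup_J\rho<\infty$ for a tiling of $\R^d$ by unit cubes. So \eqref{A1} bounds the norm under the integral by $Cr^{d/2}$, and $\tn{v_{-1}}_{2p}\le C$ for large $t$. On $[-1,0]$, \eqref{BDG} and Gronwall's lemma give $\tn{v_0}_{2p}\le C\tn{v_{-1}}_{2p}$. This proves \eqref{mom}.

All powers of $|U_t(h)|$ are therefore uniformly integrable. The remaining assertions follow from Theorem~\ref{T1}, applied along subsequences on which the covariances converge. \qed

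\end{document}
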